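\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[lem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathrm K}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KR}{\mathrm{KR}}
\newcommand{\KSp}{\mathrm{KSp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Hom}{Hom}
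\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\newcommand{\ser}[1]{\langle #1\rangle}

\title{The Ochanine genus is multiplicative\\ in fibre bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ochanine genus refines the elliptic genus of a spin manifold to a power series over the coefficients of real K-theory. We show that it is multiplicative in all spin fibre bundles with compact connected structure group. This removes the restriction on the dimension of the fibre in the work of Kreck and Stolz, and identifies the Ochanine genus as the universal multiplicative invariant of spin bordism, with no prime inverted. The result follows from an extension of the Witten rigidity theorem to mod~$2$ indices that holds for all compact Lie groups. We also obtain mod~$2$ versions of the vanishing theorems of Hirzebruch--Slodowy and Dessai.
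\end{abstract}

The elliptic genus of a spin manifold is a power series whose coefficients are indices of twisted Dirac operators. These indices are rigid under actions of compact connected Lie groups, as predicted by Witten \cite{Wi} and proved by Taubes and Bott--Taubes \cite{Ta,BT}. Consequently, the elliptic genus cannot distinguish a fibre bundle with spin fibre and compact connected structure group from a product.

The index of a real Dirac operator on an $n$-manifold is naturally an element of $\KO^{-n}(\pt)$, a group of order two when $n\equiv 1,2 \bmod 8$. Ochanine \cite{O2} refined the elliptic genus accordingly. For a real vector bundle $\xi$, put
\begin{equation}\label{eq:theta}
  \theta(\xi):=\bigotimes_{j\geq 1}\Lambda_{-q^{2j-1}}(\xi)\otimes S_{q^{2j}}(\xi).
\end{equation}
The \emph{Ochanine genus} $\beta(M)\in\KO^{-n}(\pt)[[q]]$ of a closed spin $n$-manifold $M$ is the index of the Dirac operator twisted by $\theta(TM-n)$. It is a ring homomorphism on the spin bordism ring $\Omega^{\Spin}_*$. Its constant term is the $\alpha$-invariant, and its image is the coefficient ring of the integral elliptic homology of Kreck and Stolz \cite{KS}.

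To say what is known about fibre bundles, we fix some terminology. A \emph{spin $G$-manifold} is a closed spin manifold $M$ with a smooth action of a compact Lie group $G$, together with a lift of the action to the spin structure. If $\mathcal P\to B$ is a principal $G$-bundle over a closed spin manifold, then $E=\mathcal P\times_G M$ inherits a spin structure from $M$ and $B$. We call $E\to B$ a \emph{spin fibre bundle} with structure group $G$. The Bott--Taubes theorem has the following consequence; see \cite{KS}.

\begin{maintheorem}\label{thm:old}
Let $E\to B$ be a spin fibre bundle with fibre $M$ and compact connected structure group $G$. If $\dim M\equiv 0,3 \bmod 4$, or if $G=S^1$, then $\beta(E)=\beta(M)\beta(B)$.
\end{maintheorem}

The remaining case, in which $G$ is non-abelian and $\dim M\equiv 1,2\bmod 4$, is not settled in \cite{KS}, and we know of no later treatment in the literature. The difficulty can be seen in the coefficient groups. A spin $G$-manifold has an equivariant genus
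\[
  \beta_G(M)\in\KO_G^{-n}(\pt)[[q]],
\]
and multiplicativity follows once this genus is known to be constant. The group $\KO_G^{-n}(\pt)$ has one summand $\KO^{-n}(\pt)$, $\K^{-n}(\pt)$ or $\KSp^{-n}(\pt)$ for each irreducible real representation of $G$, according to its type. Under the hypotheses of Theorem~\ref{thm:old}, the summands belonging to non-trivial representations are torsion-free, so they are detected by complex characters. In general, each representation of real type contributes a copy of $\ZZ/2$ when $n\equiv 1,2\bmod 8$, and each representation of quaternionic type contributes one when $n\equiv 5,6\bmod 8$. The usual reductions to small subgroups lose this information.

\begin{example}\label{eg:undetected}
Let $G=\Spin(4)$, let $V=\RR^4\otimes\Lambda^2\RR^4$, and let $\eta$ generate $\KO^{-1}(\pt)$. The class $\eta V\in\KO_G^{-1}(\pt)$ is not constant, since $V$ contains two $8$-dimensional irreducible summands of real type with multiplicity one. But $V$ acquires a complex structure when it is restricted to a maximal torus, or pulled back along any homomorphism $\SU(2)\to G$. So all these restrictions of $\eta V$ vanish.
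\end{example}

Our main result is that the extra hypotheses in Theorem~\ref{thm:old} are nevertheless unnecessary. We can also treat spin structures on the total space that do not come from the base.

\begin{maintheorem}\label{thm:main}
Let $G$ be a compact connected Lie group.
\begin{enumerate}[(a)]
\item Every spin fibre bundle $E\to B$ with fibre $M$ and structure group $G$ satisfies
\[
  \beta(E)=\beta(M)\,\beta(B).
\]
\item Let $E\to B$ be any smooth fibre bundle with structure group $G$ whose base and fibre are closed and connected, and let a spin structure on $E$ be given. Then either $E\to B$ is a spin fibre bundle for suitable spin structures on base and fibre, or $\beta(E)=0$.
\end{enumerate}
\end{maintheorem}

Kreck and Stolz proved that the kernel of $\beta$ consists of the classes of total spaces of $\HH\PP^2$-bundles with structure group $\PSp(3)$ over null-bordant spin manifolds \cite{KS}. Together with Theorem~\ref{thm:main}, this classifies the multiplicative invariants of spin bordism.

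\begin{cor}\label{cor:universal}
For a ring homomorphism $\psi\colon\Omega_*^{\Spin}\to R$ to an arbitrary ring, the following are equivalent:
\begin{enumerate}[(i)]
\item $\psi$ is multiplicative in all spin fibre bundles with compact connected structure group;
\item $\psi$ is multiplicative in $\HH\PP^2$-bundles with structure group $\PSp(3)$;
\item $\psi$ factors through $\beta\colon\Omega_*^{\Spin}\to\operatorname{im}\beta$.
\end{enumerate}
\end{cor}

\begin{example}[projective bundles]
Elliptic genera were originally characterized, rationally, by their vanishing on projectivizations $\PP(\xi)$ of complex vector bundles of even rank \cite{O1}. The fibre $\CC\PP^{2m-1}$ has dimension $2\bmod 4$, so Theorem~\ref{thm:old} does not cover these bundles. As $\CC\PP^{2m-1}$ is a spin boundary, Theorem~\ref{thm:main} gives $\beta(\PP(\xi))=0$ for every spin structure on $\PP(\xi)$, whether or not the base is spin.
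\end{example}

\begin{example}[Brown--Kervaire invariants]
By \cite{O2}, there are unique elements $a_i(M)\in\KO^{-n}(\pt)$ such that
\begin{equation}\label{eq:modular}
  \beta(M)=\sum_{i=0}^{\lfloor n/8\rfloor}a_i(M)\,\delta_0^{\lfloor n/4\rfloor-2i}\,\varepsilon^i,
\end{equation}
where $\delta_0=1+24q+\cdots$ and $\varepsilon=q+\cdots$ are the standard modular forms of level two. In dimension $8m+2$, the top coefficient $a_m$ is Ochanine's invariant $k$, which is a Brown--Kervaire invariant \cite{Kl}. Hence $k(E)=k(M\times B)$ for every spin fibre bundle of total dimension $8m+2$ with compact connected structure group.
\end{example}

We deduce Theorem~\ref{thm:main} from the following rigidity theorem, in which $G$ need not be connected.

\begin{maintheorem}\label{thm:rigid}
Let $G$ be a compact Lie group and $M$ a spin $G$-manifold of any dimension $n$. Then $\beta_G(M)$ lies in the image of the inflation map
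\[
  \KO^{-n}_{\pi_0G}(\pt)[[q]]\longrightarrow\KO_G^{-n}(\pt)[[q]].
\]
In particular, $\beta_G(M)=\beta(M)$ if $G$ is connected.
\end{maintheorem}

\subsection*{Applications to fixed point sets}
Let $g$ be an orientation-preserving isometry of $M$. At a fixed point $x$, it rotates certain mutually orthogonal planes in $T_xM$ by angles $\vartheta_1,\dots,\vartheta_l\in(0,\pi]$ and fixes their orthogonal complement. Put
\[
  a(g):=\min_{x\in M^g}\frac{\vartheta_1+\dots+\vartheta_l}{2\pi},
\]
with $a(g)=\infty$ if $M^g$ is empty. For an involution, $a(g)$ is a quarter of the codimension of $M^g$. If $g$ has finite order and is part of a circle action, then the integer-valued elliptic genus of $M$ vanishes to order at least $a(g)$ at $q=0$. This is due to Hirzebruch and Slodowy \cite{HS} for involutions, and to Dessai \cite{De} in general. The mod~$2$ version needs a different hypothesis.

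\begin{maintheorem}\label{thm:vanishing}
Let $G$ be a compact, connected and simply-connected Lie group acting smoothly on a closed spin $n$-manifold $M$. Let $g\in G$ be an element of finite order that is conjugate to its inverse. Then the coefficient of $q^j$ in $\beta(M)$ vanishes for all $j<a(g)$. If $a(g)>\lfloor n/8\rfloor$, then $\beta(M)=0$.
\end{maintheorem}

For $G=\SU(2)$ and $j=0$, this recovers the theorem of Lawson and Yau \cite{LY} that a connected spin manifold with a non-trivial $\SU(2)$-action has vanishing $\alpha$-invariant. For $n=8m+2$, it shows that $k(M)=0$ whenever some involution in $G$ has a fixed point set of dimension at most $4m$.

\begin{example}[$E_6/\Spin(10)$]
The condition on $g$ cannot be dropped. The $33$-manifold $M=E_6/\Spin(10)$ is a principal circle bundle over the hermitian symmetric space $\mathrm{EIII}$, which is spin and has signature $3$. In the notation of \eqref{eq:modular}, this signature equals $\sum_i 64^{4-i}a_i(\mathrm{EIII})$, so $a_4(\mathrm{EIII})$ is odd. Thus $\beta(M)=\eta\cdot\beta(\mathrm{EIII})\neq0$. On the other hand, $\Spin(10)$ has smaller rank than $E_6$, so some elements of finite order in $E_6$ have no fixed points on $M$.
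\end{example}

\subsection*{Relation to earlier work}
The recursion that we use for circle actions is due to Taubes \cite{Ta}. We perform it on the fixed point set, as Liu, Ma and Zhang \cite{LMZ} do in their proof of rigidity for families in complex K-theory. The passage to fixed point sets of finite cyclic subgroups is that of \cite{Ta,BT}. Our contribution is to carry out this argument equivariantly for the whole normalizer of the circle, partly acting antilinearly, and to show that the resulting information determines $\beta_G(M)$. For connected $G$, the torsion in $\KO_G^*(\pt)$ is described by the Tate cohomology of the representation ring with respect to duality. Our detection argument adapts the method, used for example by Hemmert and Zibrowius \cite[\S\,2.3]{HZ}, of controlling such Tate cohomology classes through their leading self-dual weights. The vanishing of $\beta(M)$ for circle actions of odd type, which reappears in the proof of Theorem~\ref{thm:main}(b), is due to Bendersky and Ochanine; see \cite{On}.

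\tableofcontents

\section{Overview}\label{sec:overview}
Write $S$ for the circle group. Given a non-trivial homomorphism $\phi\colon S\to G$, consider the closed subgroup
\begin{equation}\label{eq:Gamma}
  \Gamma:=\{\gamma\in G\mid \gamma\phi\gamma^{-1}=\phi^{\pm1}\},
\end{equation}
and let $\kappa(\gamma)=\pm1$ denote the exponent. If $V$ is a real representation of $G$, an element with $\kappa(\gamma)=-1$ interchanges the $S$-weight spaces $V_m$ and $V_{-m}$ of $V\otimes\CC$. So does complex conjugation, and the composite acts antilinearly on $V_m$. Each weight space thereby becomes a Real representation of $\Gamma$. Recording the weight by a variable $z$, we obtain a homomorphism
\begin{equation}\label{eq:restriction}
  \phi^*\colon \KO_G^{-n}(\pt)\longrightarrow\KR_\Gamma^{-n}(\pt)[z^{\pm1}].
\end{equation}
Theorem~\ref{thm:rigid} is the combination of two statements.
\begin{description}
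\item[(circle)] For each $\phi$, the series $\phi^*\beta_G(M)$ is independent of $z$.
\item[(detection)] If $x\in\KO_G^{-n}(\pt)$ and $\phi^*x$ is independent of $z$ for each $\phi$, then $x$ is inflated from $\pi_0G$.
\end{description}

Since our coefficients contain torsion, we cannot regard the equivariant genus as a meromorphic function. Instead, we expand the fixed point formula as a formal series in $z$ and $q$, in a direction that depends on a real parameter (\S\,\ref{sec:local}). The expansion changes when the parameter crosses a wall. On both sides of the wall, however, its index equals the index of one and the same class on the fixed point set of a finite subgroup of $S$ (\S\,\ref{sec:wall}). It follows that the genus is invariant under $z\mapsto zq^2$, which implies (circle). All classes in this argument come from subbundles of the spinor bundle of $M$. No orientations of fixed point sets are chosen, so the antilinear symmetries are respected throughout.

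We prove (detection) in \S\,\ref{sec:detection}, by taking $\phi$ dual to a weight of maximal length. Theorems~\ref{thm:main} and~\ref{thm:vanishing} are deduced in \S\,\ref{sec:main} and \S\,\ref{sec:vanishing}.

\section{The setup}

\subsection{Real K-theory and the index}\label{sec:KR}
An \emph{augmented group} is a compact Lie group $\Gamma$ with a continuous homomorphism $\kappa\colon\Gamma\to\{\pm1\}$. A \emph{Real $\Gamma$-bundle} over a $\Gamma$-space is a complex vector bundle with a compatible action in which $\gamma$ is linear if $\kappa(\gamma)=1$ and antilinear otherwise. We write $\KR_\Gamma(X)$ for the corresponding K-theory with compact supports \cite{Ka}, and $\KR_\Gamma^{-n}(X):=\KR_\Gamma(X\times\RR^n)$. The complexification $\xi_\CC$ of a real $\Gamma$-bundle $\xi$ is a Real $\Gamma$-bundle, with $\Gamma$ acting on $\CC$ by conjugation through $\kappa$.

This theory is a special case of Atiyah's equivariant Real K-theory. Indeed, $\KR_\Gamma(X)$ is Atiyah's group of the space $X\times\{\pm1\}$, where $\Gamma$ carries the trivial involution and acts on the second factor through $\kappa$, and where the involution of the space exchanges the two copies of $X$. In particular, every Real $\Gamma$-bundle $\xi$ has a Thom isomorphism \cite{At}. The Thom class restricts on the zero section to
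\[
  e(\xi):=\sum_i(-1)^i\Lambda^i\xi .
\]
We have $e(\xi\oplus\xi')=e(\xi)e(\xi')$. If $\xi$ has rank $d$, the natural isomorphisms $\Lambda^i\xi\cong\det\xi\otimes\Lambda^{d-i}\xi^*$ give
\begin{equation}\label{eq:duality}
  e(\xi)=(-1)^d\det(\xi)\,e(\xi^*).
\end{equation}
Ranks are allowed to be locally constant. Formulas involving them are to be read separately on the invariant open and closed subsets on which they are constant.

If $\Gamma$ acts trivially on $X$, the isotypic decomposition of bundles gives, as in \cite[\S\,2]{Se},
\begin{equation}\label{eq:isotypic}
  \KR_\Gamma(X)\cong\bigoplus_U \K_{D_U}(X).
\end{equation}
Here $U$ runs over the irreducible Real representations, $D_U=\End_\Gamma(U)$ is $\RR$, $\CC$ or $\HH$, and a bundle $\xi$ of $D_U$-modules corresponds to $U\otimes_{D_U}\xi$.

An ordinary compact Lie group $G$ determines the augmented group $G^+:=G\times\{\pm1\}$, with $\kappa$ the second projection. We let the second factor act trivially on $G$-manifolds and on real $G$-bundles. Complexification then identifies $\KO_G^{-n}(\pt)$ with $\KR_{G^+}^{-n}(\pt)$.

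For a $\Gamma$-manifold $X$, let $\tau X$ be the $\Gamma$-space $i\,TX\subset TX_\CC$. If $X$ is closed, embed it equivariantly in a real representation $U$, with normal bundle $\nu$. Then $\tau X$ has a tubular neighbourhood in $\tau U=U_\CC$ that is isomorphic to the pullback of $\nu_\CC$. The Thom isomorphism for $\nu_\CC$, extension from this open subset, and the inverse Thom isomorphism for $U_\CC$ define the topological index
\[
  \ind_X\colon\KR_\Gamma^{-n}(\tau X)\longrightarrow\KR_\Gamma^{-n}(U_\CC)\cong\KR_\Gamma^{-n}(\pt)
\]
of \cite{AS1,AS5}. It is independent of the embedding, linear over $\KR_\Gamma(\pt)$, and compatible with restriction along homomorphisms of augmented groups.

\subsection{Spinors}\label{sec:spinors}
Let $M$ be a spin $G$-manifold of dimension $n$ with an invariant metric. Let $\Delta$ be the complexification of the graded real bundle associated with the spin structure and the left action of $\Spin(n)$ on the Clifford algebra $\mathrm{Cl}_n$. Write $c$ for Clifford multiplication by $TM_\CC$ on $\Delta$, with $c(w)^2=-|w|^2$ for real $w$. For $y\in\RR^n$, let $\rho(y)$ be the composite of the grading operator and right multiplication by $y$. It anticommutes with each $c(w)$ and has square $|y|^2$. The odd self-adjoint endomorphism
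\begin{equation}\label{eq:symbol}
  c(w)+\rho(y),\qquad (w,y)\in\tau M\times\RR^n,
\end{equation}
is $G^+$-equivariant and has square $|w|^2+|y|^2$. It defines the symbol class $\sigma\in\KR_{G^+}^{-n}(\tau M)$ of the Clifford-linear Dirac operator. Thus
\begin{equation}\label{eq:beta}
  \beta_G(M)=\ind_M\bigl(\sigma\cdot\theta(TM_\CC-n)\bigr);
\end{equation}
see \cite{AS5} and \cite[III.16]{LM}. This topological description is the only one that we use.

Now let $K\to G^+$ be a homomorphism of augmented groups, and let $X\subset M$ be a closed $K$-invariant submanifold. Let $Q$ be a $K$-invariant subbundle of the complexified normal bundle of $X$ that is isotropic for the complex bilinear extension of the metric. This form identifies the conjugate subbundle $\overline Q$ with $Q^*$ as a Real $K$-bundle. Define
\[
  \Delta_Q:=\{\psi\in\Delta|_X \mid c(w)\psi=0\text{ for all } w\in\overline Q\}.
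\]
This is a graded Real $K$-bundle. Over $\tau X\times\RR^n$, the operator \eqref{eq:symbol} anticommutes with Clifford multiplication by normal vectors. It therefore preserves $\Delta_Q$ and defines a class
\[
  \sigma_Q\in\KR_K^{-n}(\tau X).
\]
The construction commutes with restriction to smaller submanifolds, and $\sigma_0=\sigma|_{\tau X}$.

\begin{lem}\label{lem:vacuum}
If $Q=Q_1\oplus Q_2$ is a $K$-invariant decomposition that is orthogonal for the hermitian metric, then $\sigma_{Q_1}=e(Q_2)\,\sigma_Q$.
\end{lem}
\begin{proof}
The bundle $\Delta_{Q_1}$ is a module over the Clifford algebra of $Q_2\oplus\overline Q_2$, which is $\End(\Lambda Q_2)$. The subbundle annihilated by $\overline Q_2$ is $\Delta_Q$. So Clifford multiplication is an isomorphism of graded Real $K$-bundles $\Lambda Q_2\otimes\Delta_Q\to\Delta_{Q_1}$. On $\Lambda^iQ_2\otimes\Delta_Q$, the operator \eqref{eq:symbol} corresponds to $(-1)^i$ times the same operator on the second factor. This sign is removed by conjugation with the grading operator. The shift of the grading by $i$ multiplies the class by $(-1)^i$, and summing over $i$ gives the claim.
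\end{proof}

\subsection{Formal series and localization}\label{sec:series}
Let $\Gamma$ be an augmented group, acting on $S$ by $\zeta\mapsto\zeta^{\kappa(\gamma)}$. The semidirect product $K:=S\rtimes\Gamma$ is augmented through $\Gamma$. Let $z$ denote the Real representation $\CC$ of $K$ on which $S$ acts by multiplication and $\Gamma$ by conjugation through $\kappa$. If $S$ acts trivially on $X$, then $\Gamma$ preserves each $S$-weight subbundle of a Real $K$-bundle over $X$, because the elements that invert $S$ act antilinearly. Hence
\[
  \KR_K^{-n}(X)=\KR_\Gamma^{-n}(X)[z^{\pm1}].
\]

For an irrational number $t$, define the \emph{$t$-order} of a monomial $z^mq^j$, with $m\in\ZZ$ and $j\in\QQ$, to be $j+tm$. Every monomial other than $1$ has non-zero $t$-order. For an abelian group $A$, let $A\ser t$ be the group of formal sums $\sum a_{m,j}z^mq^j$ over $A$ that have only finitely many non-zero terms of $t$-order below any given bound. If $A$ is a ring, then $A\ser t$ is a ring, complete with respect to the $t$-order, and similarly for modules. Series for different values of $t$ are compared coefficient by coefficient. For $r\in\QQ$, the substitution
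\[
  \sh_r\colon z^mq^j\longmapsto z^mq^{j+rm}
\]
is a bijection on formal sums. It restricts to a continuous isomorphism $A\ser{r+t}\to A\ser t$ that respects products.

Let $\xi$ be a Real $\Gamma$-bundle over a compact space $X$, and let $\mu\neq1$ be a monomial. Then
\[
  e(\xi\mu):=\sum_i(-1)^i\Lambda^i\xi\cdot\mu^i
\]
is a unit in $\KR_\Gamma(X)\ser t$. If $\mu$ has positive $t$-order, its inverse is the geometric series in $1-e(\xi\mu)$. If $\mu$ has negative $t$-order, we first apply \eqref{eq:duality}, with $(\xi\mu)^*=\xi^*\mu^{-1}$ and $\det(\xi\mu)=\det(\xi)\mu^d$. As a formal sum, the inverse depends only on the sign of the $t$-order of $\mu$.

The localization formula of Atiyah and Segal \cite{ASe} holds in this setting without any loss of torsion.

\begin{lem}\label{lem:localization}
Let $X$ be a closed $K$-manifold, let $N$ be the normal bundle of $F:=X^S$, and let $t$ be irrational. For every $u\in\KR_K^{-n}(\tau X)$,
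\[
  \ind_X(u)=\ind_F\bigl(u|_{\tau F}\cdot e(N_\CC)^{-1}\bigr)\quad\text{in }\KR_\Gamma^{-n}(\pt)\ser t,
\]
where $\ind_F$ is applied to each coefficient. The same holds for a power series $u$ in a fractional power of $q$ with coefficients in $\KR_K^{-n}(\tau X)$, provided that $u|_{\tau F}\in\KR_\Gamma^{-n}(\tau F)\ser t$.
\end{lem}
\begin{proof}
Embed $X$ in a real representation $U=U^S\oplus V$ of $K$, with normal bundle $\nu$. Then $\nu|_F=\nu_F\oplus V/N$, where $\nu_F$ is the normal bundle of $F$ in $U^S$. By definition of the index, the product of $u$ and the Thom class of $\nu_\CC$, extended to $U_\CC$, equals $\ind_X(u)$ times the Thom class of $U_\CC$. Restrict this equation to $U^S_\CC$. The $S$-fixed part of the tubular neighbourhood of $\tau X$ is a tubular neighbourhood of $\tau F$ in $U^S_\CC$, so we obtain
\[
  \ind_F\bigl(u|_{\tau F}\cdot e((V/N)_\CC)\bigr)=\ind_X(u)\cdot e(V_\CC).
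\]
Neither $V_\CC$ nor $N_\CC$ contains the weight zero. Hence $e(V_\CC)$ and $e(N_\CC)$ become units, and $e(V_\CC)=e(N_\CC)e((V/N)_\CC)$ gives the formula. The last statement follows by treating each power of $q$ separately, since $e(N_\CC)^{-1}$ does not involve $q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rigid}}
Fix a spin $G$-manifold $M$ and a non-trivial homomorphism $\phi\colon S\to G$. Let $\Gamma$ be the augmented group \eqref{eq:Gamma}, and let $K=S\rtimes\Gamma$. The map \eqref{eq:restriction} is restriction along
\[
  K\to G^+,\qquad(\zeta,\gamma)\mapsto(\phi(\zeta)\gamma,\kappa(\gamma)).
\]
As $\theta(n)$ is a unit in $\ZZ[[q]]$, we may work with the series
\[
  \Phi:=\theta(n)\cdot\phi^*\beta_G(M)=\ind_M\bigl(\sigma\cdot\theta(TM_\CC)\bigr)\in\KR_\Gamma^{-n}(\pt)[z^{\pm1}][[q]].
\]

\subsection{The local term}\label{sec:local}
Let $F:=M^S$, and decompose its complexified normal bundle into weight bundles:
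\[
  N_\CC=\bigoplus_{v\neq0}N_vz^v,\qquad N_{-v}\cong N_v^*.
\]
Let $v_0$ be a positive common multiple of the weights that occur. In terms of $e$, the definition \eqref{eq:theta} reads
\begin{equation}\label{eq:theta-e}
  \theta(x)=\prod_{j\geq1}e(xq^j)^{(-1)^{j+1}}.
\end{equation}
For irrational $t$, define
\begin{align*}
  L_t&:=\sigma|_{\tau F}\cdot\theta(TM_\CC|_F)\cdot e(N_\CC)^{-1}\in\KR_\Gamma^{-n}(\tau F)\ser t,\\
  \Psi_t&:=\ind_F(L_t).
\end{align*}
Here all inverses, including those in \eqref{eq:theta-e}, are taken in $\KR_\Gamma(F)\ser t$. The infinite product converges because only finitely many weights occur.

\begin{lem}\label{lem:chambers}
If no point of $\frac1{v_0}\ZZ$ lies between $t$ and $t'$, then $\Psi_t=\Psi_{t'}$.
\end{lem}
\begin{proof}
Apart from $\sigma|_{\tau F}$, each factor of $L_t$ has the form $e(\xi z^vq^j)^{\pm1}$, where $j\in\ZZ$ and $v$ is zero or a divisor of $v_0$. The numbers $j+tv$ and $j+t'v$ have the same sign. So each factor is the same formal sum for $t$ and for $t'$, and $L_t=L_{t'}$.
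\end{proof}

Consider an expression $x=\xi z^vq^j$, where $\xi$ is a Real $\Gamma$-bundle of rank $d$ over $F$, $v\neq0$ and $j\in\QQ$. We define a unit of $\KR_\Gamma(F)\ser t$ by
\[
  f(x):=\frac{\theta(x)\,\theta(x^*)}{e(x^*)},
\]
and extend $f$ multiplicatively to finite sums of such expressions. It satisfies the usual functional equations.

\begin{lem}\label{lem:functional}
We have
\[
  f(xq)=\frac{q^d\,e(x)}{\theta(x)\theta(x^*)}
  \qquad\text{and}\qquad
  f(xq^{2m})=q^{md}f(x)\quad(m\in\ZZ).
\]
\end{lem}
\begin{proof}
Shifting the index in \eqref{eq:theta-e} gives $\theta(xq)=e(xq)/\theta(x)$ and $\theta(x^*q^{-1})=e(x^*)/\theta(x^*)$. By two applications of \eqref{eq:duality},
\[
  \frac{e(xq)\,e(x^*)}{e(x^*q^{-1})}=(-q)^d\det(x)\,e(x^*)=q^de(x).
\]
This proves the first formula. It implies $f(x)f(xq)=(-q)^d\det(x)$. Replacing $x$ by $xq$ multiplies the right side by $q^d$, so $f(xq^2)=q^df(x)$. The second formula follows by iteration.
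\end{proof}

Let $I$ be a set of non-zero integers that contains exactly one member of each pair $\pm v$. Put
\[
  P:=\bigoplus_{v\in I}N_vz^v,\qquad h:=\sum_{v\in I}v\cdot\rank N_v .
\]
Then $P$ is isotropic and $K$-invariant, and $N_\CC=P\oplus P^*$.

\begin{lem}\label{lem:local}
For each such $I$, we have $L_t=\sigma_P\cdot\theta(TF_\CC)\cdot f(P)$. Moreover, $\sh_r\sigma_P=q^{-rh/2}\sigma_P$ for all $r\in\QQ$.
\end{lem}
\begin{proof}
The first claim follows from $\sigma|_{\tau F}=e(P)\sigma_P$ (Lemma~\ref{lem:vacuum}) and $e(N_\CC)=e(P)e(P^*)$.

For the second, it suffices to show that $S$ acts on $\Delta_P$ with the single weight $-h/2$. At a point of $F$, choose a basis of weight vectors $w_i$ of $P$, with weights $v_i$. Let $w_i'$ be the basis of $\overline P$ with $w_iw_j'+w_j'w_i=\delta_{ij}$ in the Clifford algebra. The circle acts on the fibre of $\Delta$ through a lift of the isotropy representation to the spin group. So the operator that multiplies each weight vector by its weight is Clifford multiplication by
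\[
  \tfrac12\sum_i v_i\,(w_iw_i'-w_i'w_i).
\]
Indeed, this is the unique element of the complexified spin Lie algebra that has commutator $v_iw_i$ with $w_i$, has commutator $-v_iw_i'$ with $w_i'$, and commutes with $TF$. On $\Delta_P$, the product $w_iw_i'$ acts as $0$ and $w_i'w_i$ acts as $1$. The weight is therefore $-\frac12\sum_iv_i=-h/2$.
\end{proof}

\subsection{Crossing a wall}\label{sec:wall}
Fix $r\in\QQ$, and put $\zeta:=e^{\pi ir}\in S$. The subgroup generated by $\zeta$ is normal in $K$, so $Y:=M^{\phi(\zeta)}$ is a closed $K$-manifold, and $Y^S=F$. Decompose
\[
  TM_\CC|_Y=\bigoplus_{-1<s\leq1}T_s,
\]
where $\zeta$ acts on $T_s$ by $e^{\pi is}$. Each $T_s$ is $K$-invariant, since the elements that invert $\zeta$ act antilinearly. We have $T_0=TY_\CC$, and $Q:=\bigoplus_{0<s<1}T_s$ is an isotropic subbundle of the complexified normal bundle of $Y$. Write $d_s:=\rank T_s$, and define a locally constant function on $Y$ by
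\begin{equation}\label{eq:a}
  a:=\tfrac12\sum_{0<s<1}s\,d_s+\tfrac14d_1.
\end{equation}
We now put
\begin{equation}\label{eq:u}
  u_r:=q^{a}\cdot\sigma_Q\cdot\frac{\theta(T_0)}{\theta(T_1)}\cdot
  \prod_{0<s<1}(-1)^{d_s}\det(T_s)\,\frac{\theta(T_sq^s)\,\theta(T_s^*q^{-s})}{e(T_sq^s)}.
\end{equation}
Choose a positive integer $l$ with $lr\in\ZZ$. Every $s$ that occurs lies in $\frac1l\ZZ$. So each of the factors $e(\cdot)$ in \eqref{eq:u}, including those inside the $\theta$'s, has the form $e(\xi q^j)$ for a Real $K$-bundle $\xi$ over $Y$ and some $j\geq1/l$. We expand them in powers of $q$, so that
\[
  u_r\in\KR_K^{-n}(\tau Y)[[q^{1/4l}]].
\]

\begin{prop}\label{prop:wall}
For every irrational $t$ with $|t|<1/(lv_0)$, of either sign,
\[
  \sh_r\Psi_{r+t}=\ind_Y(u_r).
\]
\end{prop}
\begin{proof}
Let $N'$ be the normal bundle of $F$ in $Y$. Over $F$, each factor $e(\xi q^j)$ of \eqref{eq:u} splits into factors $e(\xi_vz^vq^j)$ with $|v|\leq v_0$. By the bound on $t$, these monomials have positive $t$-order. Hence $u_r|_{\tau F}$ lies in $\KR_\Gamma^{-n}(\tau F)\ser t$, and it is given by \eqref{eq:u} with all inverses and products formed in $\KR_\Gamma(F)\ser t$. By Lemma~\ref{lem:localization} for $Y$, it suffices to show that
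\begin{equation}\label{eq:goal}
  \sh_rL_{r+t}=u_r|_{\tau F}\cdot e(N'_\CC)^{-1}.
\end{equation}
From now on, all bundles are restricted to $F$.

For $v\neq0$, write $rv=s_v+2m_v$ with $-1<s_v\leq1$ and $m_v\in\ZZ$. Then $N_vz^v\subset T_{s_v}$. Let $I$ consist of all $v$ with $0<s_v<1$, together with all $v>0$ with $s_v\in\{0,1\}$. This set contains exactly one member of each pair $\pm v$. The corresponding bundle $P$ decomposes as
\[
  P=Q\oplus P_0\oplus P_1,\qquad P_0\oplus P_0^*=N'_\CC,\qquad P_1\oplus P_1^*=T_1,
\]
where $P_0$ and $P_1$ collect the summands with $s_v=0$ and $s_v=1$. In particular, $P_1$ has rank $d_1/2$, and
\[
  -\frac{rh}2+\sum_{v\in I}m_v\rank N_v=-\frac12\sum_{v\in I}s_v\rank N_v=-a.
\]
Lemma~\ref{lem:local} and the second formula of Lemma~\ref{lem:functional} therefore give
\begin{align}
  \sh_rL_{r+t}
  &=q^{-rh/2}\,\sigma_P\,\theta(TF_\CC)\prod_{v\in I}f(N_vz^vq^{rv})\notag\\
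  &=q^{-a}\,\sigma_P\,\theta(TF_\CC)\,f(P_0)\,f(P_1q)\prod_{0<s<1}f(T_sq^s).\label{eq:shifted}
\end{align}
We rewrite the factors using, in turn, the definition of $f$, the first formula of Lemma~\ref{lem:functional}, and \eqref{eq:duality}:
\begin{align*}
  \theta(TF_\CC)\,f(P_0)&=e(P_0)\,\theta(T_0)\,e(N'_\CC)^{-1},\\
  f(P_1q)&=q^{d_1/2}\,e(P_1)\,\theta(T_1)^{-1},\\
  f(T_sq^s)&=q^{sd_s}(-1)^{d_s}\det(T_s)\,\frac{\theta(T_sq^s)\,\theta(T_s^*q^{-s})}{e(T_sq^s)}.
\end{align*}
The powers of $q$ in front multiply to $q^{2a}$. Moreover, $e(P_0)e(P_1)\sigma_P=\sigma_Q|_{\tau F}$ by Lemma~\ref{lem:vacuum}. Substituting into \eqref{eq:shifted} gives \eqref{eq:goal}.
\end{proof}

\begin{cor}\label{cor:circle}
The series $\Phi$ is independent of $z$, and $\Phi=\ind_Y(u_r)$ for every $r\in\QQ$.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:wall}, $\Psi_t$ takes the same value at all irrational $t$ in some neighbourhood of any given rational number. Together with Lemma~\ref{lem:chambers}, this shows that the formal sum $\Psi:=\Psi_t$ does not depend on $t$. Thus $\sh_r\Psi=\ind_Y(u_r)$ for all $r$.

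For $r=0$ and for $r=2$, we have $\zeta=1$, $Y=M$ and $u_r=\sigma\cdot\theta(TM_\CC)$. Hence $\Psi=\Phi$ and $\sh_2\Phi=\Phi$. Writing $\Phi=\sum c_{m,j}z^mq^j$, we find that $c_{m,j}=c_{m,j+2m}$ for all $m$ and $j$. Since $c_{m,j}=0$ for $j<0$, it follows that $c_{m,j}=0$ whenever $m\neq0$. In particular, $\Phi$ is fixed by every $\sh_r$, which gives the second claim.
\end{proof}

\subsection{Detection by weights of maximal length}\label{sec:detection}
By \eqref{eq:isotypic}, an element of $\KO_G^{-n}(\pt)$ has one component for each irreducible real representation of $G$. It is inflated from $\pi_0G$ if and only if its non-zero components belong to representations on which the identity component $G^0$ acts trivially.

\begin{prop}\label{prop:detection}
Suppose that $x\in\KO_G^{-n}(\pt)$ is not inflated from $\pi_0G$. Then there are a non-trivial homomorphism $\phi\colon S\to G$ and an integer $m>0$ such that the coefficient of $z^m$ in $\phi^*x$ is non-zero.
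\end{prop}
\begin{proof}
Let $\mathcal V$ be the finite set of irreducible real representations at which $x$ has a non-zero component. Choose a maximal torus $T\subset G^0$, and a rational inner product on its character lattice that is invariant under the normalizer $N_G(T)$. Among the weights of all $V_\CC$ with $V\in\mathcal V$, choose a weight $\lambda$ of maximal length. By assumption, $\lambda\neq0$.

Let $\phi\colon S\to T$ be a coweight whose pairing with weights is a positive multiple of $(\lambda,-)$, and let $m>0$ be its pairing with $\lambda$. Let $\Gamma$ be as in \eqref{eq:Gamma}, regarded as a subgroup of $G^+$ by $\gamma\mapsto(\gamma,\kappa(\gamma))$. For $V\in\mathcal V$, the Cauchy--Schwarz inequality shows that the $S$-weight space $V_m\subset V_\CC$ is the $T$-weight space of $\lambda$. Let $\mathcal V'\subset\mathcal V$ be the non-empty subset on which $V_m\neq0$. We claim that restriction is a bijection
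\begin{equation}\label{eq:fully-faithful}
  \Hom_G(V,V')\xrightarrow{\ \cong\ }\Hom_\Gamma(V_m,V'_m)\qquad(V,V'\in\mathcal V').
\end{equation}

Choose positive roots for which $\lambda$ is dominant, and let $W$ be the irreducible complex representation of $G^0$ with highest weight $\lambda$. The longest weights of an irreducible representation form a single Weyl orbit. So every irreducible $G^0$-summand of $V_\CC$ that contains the weight $\lambda$ is isomorphic to $W$. Write $V[W]\subset V_\CC$ for the $W$-isotypic component. As $\lambda$ has multiplicity one in $W$, restriction gives an isomorphism
\begin{equation}\label{eq:highest}
  \Hom_{G^0}(V[W],V'[W])\cong\Hom_\CC(V_m,V_m').
\end{equation}

The group $G^+$ acts on the isomorphism classes of irreducible $G^0$-representations, its second factor by complex conjugation, and it permutes isotypic components accordingly. The stabilizer of $W$ is $G^0\Gamma$. Indeed, $\Gamma$ preserves the non-zero subspace $V_m\subset V[W]$, so it stabilizes $W$. Conversely, suppose that $(g,\pm1)$ stabilizes $W$. After multiplying $g$ by an element of $G^0$, we may assume that $g$ normalizes $T$. Then $\pm g\lambda$ is a weight of $W$ of the same length as $\lambda$. After a further multiplication by an element of $N_{G^0}(T)$, we have $\pm g\lambda=\lambda$. This means that $g\phi g^{-1}=\phi^{\pm1}$, so $(g,\pm1)\in\Gamma$.

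Since $V_\CC$ is irreducible as a Real representation of $G^+$, it is the direct sum of the distinct translates of $V[W]$. It is thus induced from $G^0\Gamma$, and
\[
  \Hom_G(V,V')=\Hom_{G^+}(V_\CC,V'_\CC)=\Hom_{G^0\Gamma}(V[W],V'[W]).
\]
Taking $\Gamma$-invariants in \eqref{eq:highest} now proves \eqref{eq:fully-faithful}.

It follows that the Real representations $V_m$, for $V\in\mathcal V'$, are irreducible and pairwise non-isomorphic, and that $V_m$ has the same endomorphism algebra $D$ as $V$. The coefficient of $z^m$ in $\phi^*$ sends a bundle $V\otimes_D\xi$ to $V_m\otimes_D\xi$. In terms of \eqref{eq:isotypic}, it therefore maps the summands indexed by $\mathcal V'$ isomorphically onto distinct summands of $\KR_\Gamma^{-n}(\pt)$, and it annihilates those indexed by $\mathcal V\setminus\mathcal V'$. Its value on $x$ is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
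By Corollary~\ref{cor:circle}, the series $\phi^*\beta_G(M)$ is independent of $z$ for every non-trivial $\phi$. By Proposition~\ref{prop:detection}, each coefficient of $\beta_G(M)$ is inflated from $\pi_0G$. If $G$ is connected, restriction to the trivial group shows that $\beta_G(M)=\beta(M)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Integration along the fibre}
Both parts of the theorem are instances of the following situation. A compact Lie group $H$ acts on a closed $n$-manifold $M$ and orthogonally on $\RR^b$, and the bundle $TM\oplus\RR^b$ has an $H$-equivariant spin structure. Moreover, $\mathcal R\to B$ is a principal $H$-bundle over a closed manifold with $TB=\mathcal R\times_H\RR^b$. Then $E:=\mathcal R\times_HM$ is a spin manifold.

The construction \eqref{eq:symbol}, applied to $TM\oplus\RR^b$, gives a class $\sigma'\in\KR_{H^+}^{-n-b}(\tau M\times i\RR^b)$. Taking the index over $M$, with $i\RR^b$ as a parameter space, we obtain
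\[
  y:=\ind_M\bigl(\sigma'\cdot\theta(TM_\CC+\CC^b-n-b)\bigr)\in\KR_{H^+}^{-n-b}(i\RR^b)[[q]].
\]
The associated bundle construction turns $y$ into a class $y_B$ on $\tau B=\mathcal R\times_Hi\RR^b$, and it turns $\sigma'$ into the symbol class of $E$. An equivariant embedding $M\subset U$ embeds $E$ in the vector bundle $\mathcal R\times_HU$ over $B$. Transitivity of the Thom isomorphism then gives
\begin{equation}\label{eq:fibre}
  \beta(E)=\ind_B(y_B);
\end{equation}
this is the multiplicative property of the topological index, cf.\ \cite[\S\,4]{AS1}.

Suppose that $M$ is a spin $G$-manifold, that $H=G\times\Spin(b)$, and that the spin structure on $TM\oplus\RR^b$ is the product structure. The spinor bundle is then a graded tensor product, so $\sigma'$ is the product of the symbol classes $\sigma$ of $M$ and $\sigma_{\RR^b}$ of $\RR^b$. Hence
\begin{equation}\label{eq:product}
  y=\beta_G(M)\cdot\sigma_{\RR^b}\cdot\theta(\CC^b-b).
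\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\mathcal R$ be the fibre product of $\mathcal P$ and the spin structure of $B$. By Theorem~\ref{thm:rigid}, we may replace $\beta_G(M)$ by $\beta(M)$ in \eqref{eq:product}. Thus $y_B$ is the product of $\beta(M)$, the symbol class of $B$, and $\theta(TB_\CC-b)$. Now apply \eqref{eq:fibre}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:universal}]
Theorem~\ref{thm:main}(a) shows that (iii) implies (i). Since $\HH\PP^2$ is a spin $\PSp(3)$-manifold, (i) implies (ii). If (ii) holds, then $\psi$ vanishes on $\HH\PP^2$-bundles with structure group $\PSp(3)$ over null-bordant spin manifolds. By the theorem of Kreck and Stolz quoted in the introduction, $\psi$ vanishes on $\ker\beta$.
\end{proof}

\subsection{Arbitrary spin structures on the total space}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Write $E=\mathcal P\times_GM$ and $b=\dim B$. The fibre $M$ has trivial normal bundle in $E$, so it is orientable. Fix an orientation. As $G$ is connected, this orients the vertical tangent bundle, and hence also $B$. Choose an invariant metric on $M$, a metric on $B$ and a connection on $\mathcal P$.

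Let $\mathcal R_0$ be the fibre product of $\mathcal P$ and the oriented orthonormal frame bundle of $B$. It is a connected principal $G\times\SO(b)$-bundle. Each point of $\mathcal R_0$ identifies $TM\oplus\RR^b$ with the restriction of $TE$ to a fibre, and so induces a spin structure on $TM\oplus\RR^b$. Its isomorphism class does not depend on the point. Give $M$ the spin structure whose stabilization lies in this class.

The lifts of elements of $G$ to the spin structure of $M$ form a double cover $\widetilde G\to G$. Likewise, the lifts of elements of $G\times\SO(b)$ to the spin structure of $TM\oplus\RR^b$ form the group
\[
  H:=(\widetilde G\times\Spin(b))/\langle(-1,-1)\rangle.
\]
Since $M$ is connected, the identification given by a point of $\mathcal R_0$ has exactly two lifts to an isomorphism of spin structures. These lifts form a principal $H$-bundle $\mathcal R\to B$, and the given spin structure of $E$ is the one associated with $\mathcal R$. So \eqref{eq:fibre} applies.

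If $\widetilde G$ is disconnected, then $\widetilde G=G\times\{\pm1\}$ and $H=G\times\Spin(b)$. In this case $M$ is a spin $G$-manifold, $\mathcal R/G$ is a spin structure on $B$, and $E\to B$ is a spin fibre bundle.

If $\widetilde G$ is connected, then $\beta_{\widetilde G}(M)$ is constant by Theorem~\ref{thm:rigid}. On the other hand, the central element $-1\in\widetilde G$ acts trivially on $M$ and by $-1$ on $\Delta$. Computing \eqref{eq:beta} with an embedding of $M$ in a representation of $G$, we see that $\beta_{\widetilde G}(M)$ has non-zero components only at representations on which this element acts by $-1$. Hence $\beta_{\widetilde G}(M)=0$. By \eqref{eq:product}, the class $y$ vanishes after restriction along $\widetilde G\times\Spin(b)\to H$. This restriction is injective: the kernel of the homomorphism acts trivially on $i\RR^b$, so passing to invariant subbundles gives a left inverse. Thus $y=0$, and $\beta(E)=0$.
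\end{proof}

\section{Proof of Theorem~\ref{thm:vanishing}}\label{sec:vanishing}
Corollary~\ref{cor:circle} expresses the image of $\beta(M)$ in $\KR_\Gamma^{-n}(\pt)[[q]]$ as an index on $Y$. To recover $\beta(M)$ from this image, we need some element of $\Gamma$ to invert the circle.

\begin{lem}\label{lem:reversible}
Let $G$ be compact, connected and simply-connected, and let $g\neq1$ be an element of finite order that is conjugate to $g^{-1}$. Then $g$ lies in the image of a homomorphism $\phi\colon S\to G$ that is conjugate to $\phi^{-1}$.
\end{lem}
\begin{proof}
The exponential map identifies the closed fundamental alcove with the set of conjugacy classes of $G$. So we may assume that $g=\exp(X)$ with $X$ in this alcove. Let $w_0$ be the longest element of the Weyl group. The point $-w_0X$ also lies in the alcove, and it represents the class of $g^{-1}$. Hence $w_0X=-X$. As $g$ has finite order, a positive integer multiple of $X$ is a coweight. This coweight is the required $\phi$.
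\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
The action lifts to the spin structure because $G$ is simply-connected. We may assume that $g\neq1$. Choose $\phi$ as in Lemma~\ref{lem:reversible}, and write $g=\phi(e^{\pi ir})$ with $r\in\QQ$. In the notation of \S\,\ref{sec:wall}, we have $Y=M^g$. The rotation angles of $g$ are $\pi s$ with multiplicity $d_s$ for $0<s<1$, and $\pi$ with multiplicity $d_1/2$. So $a(g)$ is the minimum of the function \eqref{eq:a}, and $u_r$ has no terms $q^j$ with $j<a(g)$. By Corollary~\ref{cor:circle}, the same is true of $\Phi$.

By Theorem~\ref{thm:rigid}, the series $\Phi$ is the image of $\theta(n)\beta(M)$ under
\[
  \KO^{-n}(\pt)[[q]]\longrightarrow\KR_\Gamma^{-n}(\pt)[[q]].
\]
Since $\kappa\colon\Gamma\to\{\pm1\}$ is surjective, the Real representation $\CC$ of $\Gamma$ has endomorphism algebra $\RR$. By \eqref{eq:isotypic}, the displayed map is therefore injective. As $\theta(n)$ is a unit in $\ZZ[[q]]$, this proves the first claim. If $a(g)>\lfloor n/8\rfloor$, then comparing the coefficients of $1,q,\dots,q^{\lfloor n/8\rfloor}$ in \eqref{eq:modular} shows successively that all $a_i(M)$ vanish.
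\end{proof}

\begin{thebibliography}{LMZ99}

\bibitem[Ati68]{At}
M.~F. Atiyah, \emph{Bott periodicity and the index of elliptic operators}, Quart. J. Math. Oxford (2) \textbf{19} (1968), 113--140.

\bibitem[ASe68]{ASe}
M.~F. Atiyah and G.~B. Segal, \emph{The index of elliptic operators II}, Ann. of Math. \textbf{87} (1968), 531--545.

\bibitem[ASi68]{AS1}
M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators I}, Ann. of Math. \textbf{87} (1968), 484--530.

\bibitem[ASi71]{AS5}
M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators V}, Ann. of Math. \textbf{93} (1971), 139--149.

\bibitem[BT89]{BT}
R.~Bott and C.~Taubes, \emph{On the rigidity theorems of Witten}, J. Amer. Math. Soc. \textbf{2} (1989), 137--186.

\bibitem[Des01]{De}
A.~Dessai, \emph{Cyclic actions and elliptic genera}, arXiv:math/0104255.

\bibitem[HZ21]{HZ}
T.~Hemmert and M.~Zibrowius, \emph{The Witt rings of many flag varieties are exterior algebras}, arXiv preprint, 2021.

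\bibitem[HS90]{HS}
F.~Hirzebruch and P.~Slodowy, \emph{Elliptic genera, involutions, and homogeneous spin manifolds}, Geom. Dedicata \textbf{35} (1990), 309--343.

\bibitem[Kar70]{Ka}
M.~Karoubi, \emph{Sur la K-th\'eorie \'equivariante}, in: Lecture Notes in Math. 136, Springer, 1970.

\bibitem[Kla97]{Kl}
S.~Klaus, \emph{The Ochanine $k$-invariant is a Brown--Kervaire invariant}, Topology \textbf{36} (1997), 257--270.

\bibitem[KS93]{KS}
M.~Kreck and S.~Stolz, \emph{$\HH\mathrm P^2$-bundles and elliptic homology}, Acta Math. \textbf{171} (1993), 231--261.

\bibitem[LM89]{LM}
H.~B. Lawson and M.-L. Michelsohn, \emph{Spin geometry}, Princeton University Press, 1989.

\bibitem[LY74]{LY}
H.~B. Lawson and S.-T. Yau, \emph{Scalar curvature, non-abelian group actions, and the degree of symmetry of exotic spheres}, Comment. Math. Helv. \textbf{49} (1974), 232--244.

\bibitem[LMZ99]{LMZ}
K.~Liu, X.~Ma and W.~Zhang, \emph{Rigidity and vanishing theorems in K-theory I}, arXiv:math/9912108.

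\bibitem[Och87]{O1}
S.~Ochanine, \emph{Sur les genres multiplicatifs d\'efinis par des int\'egrales elliptiques}, Topology \textbf{26} (1987), 143--151.

\bibitem[Och91]{O2}
S.~Ochanine, \emph{Elliptic genera, modular forms over $\KO_*$, and the Brown--Kervaire invariant}, Math. Z. \textbf{206} (1991), 277--291.

\bibitem[Ono92]{On}
K.~Ono, \emph{A remark on the Ochanine genus}, J. Math. Soc. Japan \textbf{44} (1992), no.~4.

\bibitem[Seg68]{Se}
G.~Segal, \emph{Equivariant K-theory}, Publ. Math. IH\'ES \textbf{34} (1968), 129--151.

\bibitem[Tau89]{Ta}
C.~H. Taubes, \emph{$S^1$ actions and elliptic genera}, Comm. Math. Phys. \textbf{122} (1989), 455--526.

\bibitem[Wit88]{Wi}
E.~Witten, \emph{The index of the Dirac operator in loop space}, in: Elliptic curves and modular forms in algebraic topology, Lecture Notes in Math. 1326, Springer, 1988, 161--181.

\end{thebibliography}

\end{document}
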